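# Automorphy lifting without adequacy, and the modularity of elliptic curves over totally real fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove an automorphy lifting theorem for polarized $p$-adic Galois representations of any dimension, for $p$ odd, with no hypothesis on the residual image. The residual representation may be inadequate, reducible or trivial. We deduce that every elliptic curve over every totally real field is modular. We also prove the Fontaine–Mazur conjecture for odd, regular, residually reducible representations of rank two over totally real fields that are ordinary or potentially diagonalizable.

## 1. Introduction

### 1.1. Known results

An automorphy lifting theorem deduces the automorphy of a Galois representation from that of a congruent one. In dimension $n$, the standard theorems [T12, BLGGT] require the residual image to be *adequate*. Guralnick, Herzig and Tiep [GHT] showed that for $n<p$ irreducible groups are adequate, apart from an explicit list. Reducible groups are never adequate. The main results beyond adequacy are the following.

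* **Rank two.** Skinner–Wiles [SW] and Pan [Pa] treat residually reducible representations, mainly when the residual splitting field is abelian over $\mathbb Q$. Dotto–Thorne [DT] treat ordinary representations over any totally real $K$ with reduction $\bar\chi_1\oplus\bar\chi_2$, provided $\bar\chi_1/\bar\chi_2$ is nontrivial on $G_{K(\zeta_p)}$. They announce that this proviso can be removed. Thorne [T26] needs no residual hypothesis, but assumes a congruence modulo a high power of $p$.
* **Rank $n$.** Thorne [T15] and Allen–Newton–Thorne [ANT] treat ordinary representations with a Steinberg place, under conditions on the residual constituents.
* **Elliptic curves over totally real fields.** Modularity is known over $\mathbb Q$ [Wi, TW, BCDT], in degree two [FLS], in degree three [DNS], and in degree four if $\sqrt5\notin K$ [Bo]. Over a given $K$ it is known for all but finitely many $j$-invariants [FLS].

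### 1.2. New results

Representations of global Galois groups are continuous and unramified at almost all places. Let $F$ be an imaginary CM field with maximal totally real subfield $K$, and let $c\in G_K$ be a complex conjugation. Write $\delta$ for the quadratic character of $F/K$ and $\epsilon$ for the cyclotomic character. Put $F_\infty=F(\zeta_{p^\infty})$.

Let $\rho:G_F\to \mathrm{GL}_n(\overline{\mathbb Q}_p)$, and let $\mu$ be a totally odd character of $G_K$. We call $(\rho,\mu)$ *polarized* if there is a nondegenerate symmetric form with
$$\langle\rho(g)x,\rho(cgc)y\rangle=\mu(g)\langle x,y\rangle .$$
*Automorphic* means attached to a regular algebraic, cuspidal, polarized automorphic representation [BLGGT, §2.1].

We call $\rho$ *nondegenerate* if $\rho(G_{F_\infty})$ is irreducible and its elements with $n$ distinct eigenvalues are dense in it. This is a condition on the Zariski closure of the image in characteristic zero. It holds if $\rho$ is irreducible, has distinct Hodge–Tate weights, and its image in $\mathrm{PGL}_n$ has connected Zariski closure. Indeed, that closure is then semisimple, so it is unchanged on passing to $G_{F_\infty}$, and by Sen's theorem it contains elements with distinct eigenvalues.

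Let $L$ be a finite extension of $\mathbb Q_\ell$. Two representations of $G_L$ are *potentially connected* if, after restriction to an open subgroup and in suitable bases, they lie on a common geometric component of the generic fibre of the lifting ring of the trivial representation. For $\ell=p$ we use the semistable lifting ring with fixed Hodge–Tate weights [Ki]. This is the potential form of the relation $\sim$ of [BLGGT, §§1.3–1.4], with semistable representations allowed.

**Theorem A.** *Let $p$ be an odd prime with $\zeta_p\notin F$. Let $(\rho_0,\mu)$ and $(\rho_1,\mu)$ be polarized, nondegenerate, $n$-dimensional representations of $G_F$. Suppose that:*

1. *$\bar\rho_0^{\,\mathrm{ss}}\cong\bar\rho_1^{\,\mathrm{ss}}$;*
2. *$\rho_0$ and $\rho_1$ are potentially connected at every finite place;*
3. *$(\rho_0,\mu)$ is automorphic.*

*Then $(\rho_1,\mu)$ is automorphic.*

**Theorem B.** *Every elliptic curve over a totally real number field is modular.*

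**Theorem C.** *Let $K$ be totally real and $p$ odd. Let $\rho:G_K\to\mathrm{GL}_2(\overline{\mathbb Q}_p)$ be irreducible, totally odd and residually reducible. Suppose $\rho$ is de Rham with distinct Hodge–Tate weights, and is either ordinary at all $v\mid p$ or potentially diagonalizable at all $v\mid p$. Then $\rho$ is automorphic.*

Theorem C covers all potentially Barsotti–Tate representations of this kind. It contains the automorphy theorem of [DT] and its announced improvement. Theorem A is a "minimal" lifting theorem, like [T12, Theorem 7.1]: hypothesis 2 is imposed away from $p$ as well. We do not treat $p=2$.

**Remark 1.1.** At $v\nmid p$, hypothesis 2 holds whenever the two monodromy operators have the same Jordan type. After restriction and conjugation, the representations agree on inertia and are trivial modulo $p^2$. The tame relation is linear in the Frobenius matrix. So $\Phi_0+(t/p)(\Phi_1-\Phi_0)$ defines a family over a power series ring in $t$ that joins them.

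### 1.3. Method

At a Taylor–Wiles prime we let a generator of inertia act by $1+s\rho(\mathrm{Frob})$. A dual Selmer class invisible to all such primes is a first-order deformation with constant trace, so it vanishes wherever the representation is irreducible. This replaces both the spanning condition and the cohomological condition in adequacy. The resulting bounds do not depend on the number field (§3).

We then construct an irreducible family of global representations through $\rho_0$ and $\rho_1$. Solvable base change provides such a family to high finite order, irreducible away from the closed point. A Newton iteration makes it exact (§4). Finally, automorphy propagates along the family (§§5–7).

Several ideas are borrowed. Ultrapatching comes from [Sc, Pa, NT], and ultraprimes from [Sw]. Patched Galois groups also appear in [DT], and uniformity under base change is central to [T26]. Lemma 3.1 is a form of Carayol's lemma [Ca]. The iteration is modelled on [El] and [FKP]. Sections 5 and 7 adapt [NT] and [WWE], and §6 uses Hochster's idea of a solid module [Ho].

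## 2. Reductions

Until the end of §7 we assume the hypotheses of Theorem A. Let $E/\mathbb Q_p$ be a sufficiently large finite extension, with integers $\mathcal O$, uniformizer $\varpi$ and residue field $k$. After twisting by an algebraic character [BLGGT, Lemma A.2.5], we may assume $\mu=\epsilon^{1-n}\delta^n$.

**Lemma 2.1.** *After enlarging $E$, there are bases in which the $\rho_i$ take values in $\mathrm{GL}_n(\mathcal O)$, have equal reductions, and satisfy $\rho_i(cgc)=\mu(g)\,{}^t\rho_i(g)^{-1}$.*

*Proof.* For each $i$, choose a stable lattice $X$ that is maximal subject to being contained in its dual $X^*$. If $X^*/X$ had exponent $\varpi^e$ with $e\ge2$, then $X+\varpi^{e-1}X^*$ would contradict maximality. So $\varpi X^*\subset X$, and $X+\varpi^{1/2}X^*$ is a self-dual stable lattice over $\mathcal O[\varpi^{1/2}]$.

In the reduction of this lattice, take a composition series of a maximal isotropic submodule, together with the orthogonal complements of its terms. This flag has semisimple graded pieces, since the middle one has no isotropic submodule. It is defined by a cocharacter of the orthogonal group, which lifts to an integral cocharacter $\lambda$. Conjugating by $\lambda(\varpi^{1/m})$, for $m$ large, replaces the reduction by its associated graded. So both reductions may be taken semisimple, hence isomorphic.

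Two invariant nondegenerate symmetric forms on the reduction differ by a self-adjoint module automorphism $u$. As $p$ is odd, $u$ has a square root in $\bar k[u]$, which gives an equivariant isometry. Choose corresponding orthonormal bases and lift them to orthonormal bases. ∎

Let $\mathcal G_n=(\mathrm{GL}_n\times\mathrm{GL}_1)\rtimes\{1,\jmath\}$ be the group of [CHT, §2.1]. Each $\rho_i$ extends to $r_i:G_K\to\mathcal G_n(\mathcal O)$ with multiplier $\mu$ and $r_i(c)=\jmath$. These have the same reduction $\bar r$.

All lifts $r$ of $\bar r$ below have multiplier $\mu$, and $\rho$ denotes the corresponding $n$-dimensional representation of the index two subgroup. In the adjoint action on $M_n$, the element $\jmath$ acts by $X\mapsto-{}^tX$. In particular, the action on scalars is by $\delta$.

**Base change.** We use two kinds of totally real extension $K'/K$, replacing $F$ by $FK'$.

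* Layers of the cyclotomic $\mathbb Z_p$-extension. These do not change $F_\infty$.
* Solvable Galois extensions with prescribed completions at finitely many places, linearly disjoint from a given finite extension [CHT, Lemma 4.1.2]. A compact $p$-adic Lie group has open Frattini subgroup. So we can preserve the image of any given homomorphism from $G_K$ to such a group. We always preserve the image of $(r_0,r_1,\epsilon)$.

Both kinds preserve the hypotheses of Theorem A, and its conclusion descends [BLGGT, Lemma 2.2.2].

We may therefore assume that $4\mid[K:\mathbb Q]$, that $F/K$ is unramified at all finite places, and that the $\rho_i$ are semistable above $p$. We may also assume that the $r_i$ are unramified outside a finite set $S$ of finite places of $K$, all split in $F$. We include in $S$ the places above $p$ and at least one other place.

For $v\in S$, choose a place of $F$ above $v$ and let $G_v\subset G_F$ be a decomposition group there. It is topologically finitely generated. After a base change, we choose places above those already chosen. Fix $h$ such that the Hodge–Tate weights of $\rho_0$ lie in $[-h,h]$.

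**Lemma 2.2.** *In the bases of Lemma 2.1, the restrictions of $\rho_0$ and $\rho_1$ to a small open subgroup $H\subset G_v$ lie on a common component.*

*Proof.* By hypothesis this holds for some conjugates $\rho_i'=g_i^{-1}\rho_ig_i$, and it remains true for them when $H$ shrinks. We may take $g_i\in\mathrm{SL}_n(E)$. Writing $g_i$ as a product of elementary matrices gives $g_i(t)\in\mathrm{SL}_n(E[t])$ with $g_i(0)=1$ and $g_i(\varpi)=g_i$.

For small $H$, the representation $g_i(t)\rho_i'g_i(t)^{-1}$ is a lift of the trivial representation to $\mathcal O[[t]]$. For $t$ near $0$ it lies on every component containing $\rho'_i$, because conjugation by $1+\varpi M_n(\mathcal O)$ preserves components [BLGGT, Lemma 1.2.2]. The equations of such a component therefore vanish identically in $t$. Put $t=\varpi$. ∎

Let $A_v$ be the reduced $\mathcal O$-flat ring of such a component, and put
$$B=\Big(\widehat{\bigotimes}_{v\in S}A_v\Big)^{\mathrm{red}}[[t]].$$
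This is an $\mathcal O$-flat domain, and it remains one when $E$ is enlarged [BLGHT, Lemma 3.3]. The $\rho_i$ define maps $\xi_i:B\to\mathcal O$, where we set $\xi_0(t)=0$ and $\xi_1(t)=\varpi$.

Put $I=\ker\xi_0\cap\ker\xi_1$. Then $B/I=\mathcal O\times_k\mathcal O$, so we have
$$r_I=(r_0,r_1):G_K\to\mathcal G_n(B/I).$$

Call a representation over $B$ of an open subgroup of $G_v$ *admissible* if $v\nmid p$, or if all its $\overline{\mathbb Q}_p$-specializations are semistable with weights in $[-h,h]$. We have two facts.

**(2.1)** For each $v\in S$, the restriction of $\rho_I$ to some open subgroup of $G_v$ has an admissible lift to $B$.

**(2.2)** For some $a\ge1$, the $B$-span of $\rho_I(G_{F_\infty})$ contains $\mathfrak m_B^aM_n(B/I)$.

The second is Burnside's theorem, since $(B/I)[1/p]=E\times E$. Admissibility is stable under conjugation and restriction. So both facts persist under our base changes, **with the same $B$ and $a$**.

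## 3. Taylor–Wiles primes without adequacy

Fix a nonprincipal ultrafilter $\mathcal U$ on the positive integers. "Most $N$" means all $N$ in some member of $\mathcal U$. Let $\Gamma\supset\Gamma_F\supset\Gamma_\infty$ be the ultrapowers of $G_K\supset G_F\supset G_{F_\infty}$, regarded as abstract groups. We embed $G_K$ diagonally in $\Gamma$. The maps $r_i,\epsilon,\delta,\mu$ extend to $\Gamma$ by taking limits along $\mathcal U$.

A *Taylor–Wiles prime* is a sequence $w=(w_N)$ of places of $K$ outside $S$, with $w_N$ split completely in $F(\zeta_{p^N})$. We choose a place of $\overline K$ above each $w_N$. Lifts of geometric Frobenius and of a generator of tame inertia then define $\varphi_w,\tau_w\in\Gamma_F$.

An element $\gamma\in\Gamma_F$ is *regular* if $\rho_0(\gamma)$ and $\rho_1(\gamma)$ each have $n$ distinct eigenvalues. The prime $w$ is *regular* if $\varphi_w$ is. The letter $Q$ always denotes a finite set of regular Taylor–Wiles primes whose $N$-th components are distinct. These components form the set $Q_N$.

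A *$Q$-map* from $\Gamma$ to a finite set is a map $(\gamma_N)\mapsto\lim_{\mathcal U}f_N(\gamma_N)$, with $f_N$ continuous on $G_{K,S\cup Q_N}$. It determines the $f_N$ for most $N$. A *$Q$-representation* over a complete Noetherian local $\mathcal O$-algebra $A$ with residue field $k$ is a lift $\Gamma\to\mathcal G_n(A)$ of $\bar r$ whose finite reductions are $Q$-maps.

Let $r$ be a $Q$-representation, $Y$ an $A$-module of finite length, and $W$ a Tate twist of $M_n(Y)$ with the adjoint action. Put
$$H^1(Q,W)=\prod\nolimits_{\mathcal U}H^1(G_{K,S\cup Q_N},W).$$
This is the group $Z^1(Q,W)$ of cocycles that are $Q$-maps, modulo coboundaries. It is finite because $|Q_N|$ is constant. It follows that there are only finitely many $Q$-representations over a finite ring.

For Artinian $Y$, we define $Z^1$ and $H^1$ as direct limits over finite submodules. Then $Z^1(Q,W)$ is $\mathfrak m_A$-power torsion with finite socle. So it is Artinian and countable.

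For a cocycle $\phi$ with values in $M_n(Y)$, put
$$t_\phi(g)=\operatorname{tr}\big(\phi(g)\rho(g)\big).$$
For the adjoint action, $t_\phi=0$ if $\phi$ is a coboundary. The next lemma is a converse.

**Lemma 3.1.** *Let $\rho:H\to\mathrm{GL}_n(A)$ be a representation of any group over any commutative ring. Suppose the $A$-span of $\rho(H)$ contains $\beta M_n(A)$, where $\beta\in A$. Let $Y$ be an $A$-module and $\phi:H\to M_n(Y)$ a cocycle with $t_\phi=0$. Then $\beta^3\phi$ is a coboundary.*

*Proof.* Extend $D(g)=\phi(g)\rho(g)$ linearly to $A[H]$. Then
$$D(xy)=D(x)\rho(y)+\rho(x)D(y),\qquad \operatorname{tr}D=0.$$
If $\rho(x)=0$, then $\operatorname{tr}(D(x)\rho(y))=0$ for all $y$, so $\beta D(x)=0$.

For $X\in M_n(A)$, choose $\tilde X\in A[H]$ with $\rho(\tilde X)=\beta X$, and put $D'(X)=\beta^2D(\tilde X)$. This is well defined and $A$-linear. The elements $\tilde X\tilde Z$ and $\beta\widetilde{XZ}$ have the same image under $\rho$, so
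$$D'(XZ)=\beta D(\tilde X\tilde Z)=D'(X)Z+XD'(Z).$$
Every $A$-linear derivation of $M_n(A)$ into a bimodule is inner. Since $D'(\rho(g))=\beta^3\phi(g)\rho(g)$, the lemma follows. ∎

Write $Y^\vee$ for the Pontryagin dual of $Y$.

**Proposition 3.2.** *Let $r$ be a $Q$-representation over $A$ such that the span of $\rho(\Gamma_\infty)$ contains $\beta M_n(A)$. Let $Y$ be a finitely generated $A$-module, and put $W=M_n(Y^\vee)(1)$. There is a finite set $Q'$ of regular Taylor–Wiles primes, disjoint from $Q$, such that $\beta^4$ kills*
$$\{[\phi]\in H^1(Q,W):\ t_\phi(\varphi_w)=0\text{ for all }w\in Q'\}.$$

*Proof.* Every coset of a finite index subgroup of $\Gamma_\infty$ contains a regular element. Indeed, its image in the compact $p$-adic Lie group $(\rho_0,\rho_1)(G_{F_\infty})$ is open. Regular elements are dense in that group, by nondegeneracy and because the two projections are open.

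For $\phi\in Z^1(Q,W)$, the function $t_\phi$ factors through a finite quotient of $\Gamma_\infty$. So if it vanishes on the regular elements, it vanishes on $\Gamma_\infty$. Since $Z^1(Q,W)$ is Artinian, there are finitely many regular $\gamma_i\in\Gamma_\infty$ such that the equations $t_\phi(\gamma_i)=0$ imply $t_\phi|_{\Gamma_\infty}=0$.

List the elements of $Z^1(Q,W)$ and the finite reductions of $r,r_0,r_1$ as $f^{(1)},f^{(2)},\dots$. By Chebotarev's theorem, choose a new place $w_{i,N}$ whose Frobenius agrees with $\gamma_{i,N}$ on $F(\zeta_{p^N})$ and under $f_N^{(1)},\dots,f_N^{(N)}$. Then $w_i$ is regular, and $t_\phi(\varphi_{w_i})=t_\phi(\gamma_i)$ for all $\phi$. Let $Q'$ be the set of the $w_i$.

Suppose $\phi$ satisfies the displayed conditions. By Lemma 3.1, $\beta^3\phi$ is cohomologous to a cocycle $\Gamma/\Gamma_\infty\to W^{\Gamma_\infty}$. Elements of $W^{\Gamma_\infty}$ commute with $\beta M_n(A)$, so $\beta W^{\Gamma_\infty}$ consists of scalar matrices. Thus $\beta^4[\phi]$ comes from
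$$H^1(\Gamma/\Gamma_\infty,\,Y^\vee(\delta\epsilon)).$$
This group vanishes: $\Gamma/\Gamma_\infty$ is abelian, and $\delta\epsilon$ is nontrivial modulo $p$ because $\zeta_p\notin F$. ∎

## 4. A family through the two representations

**Theorem 4.1.** *After base change, there are a set $Q$ and a $Q$-representation $r_B$ over $B$ that lifts $r_I$ and is admissible at every $v\in S$.*

Say that a representation over $B/J$, where $J\subset\mathfrak m_B^{a+1}$, *spans* if the span of $\rho(\Gamma_\infty)$ contains $\mathfrak m_B^aM_n(B/J)$. By Nakayama's lemma, this depends only on its reduction modulo $\mathfrak m_B^{a+1}$.

### 4.1. An approximate family

**Proposition 4.2.** *Let $J\subset\mathfrak m_B^{a+1}I$ be an ideal with $I/J$ finite. After base change, $r_I$ lifts to $r:G_{K,S}\to\mathcal G_n(B/J)$ such that $r$ spans and each $\rho|_{G_v}$, $v\in S$, has an admissible lift $\sigma_v$ to $B$.*

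*Proof.* Filter $I\supset\mathfrak m_BI\supset\dots\supset J$ by ideals whose successive quotients are killed by $\mathfrak m_B$. The obstruction to each lifting step lies in $H^2(G_K,W)$ for a finite $p$-torsion module $W$. The cyclotomic $\mathbb Z_p$-extension of $K$ has $p$-cohomological dimension at most $1$ [Se, II.3.3, Proposition 9]. So each obstruction dies in a finite layer, and we can perform all the steps. The lifts are ramified at finitely many places.

We modify the first step before continuing. Let $r'$ be the lift to $B/\mathfrak m_BI$. Put $W=M_n(I/\mathfrak m_BI)$ and $L=F(\bar\rho,\zeta_p)$. For each $X\in W$, choose a different place $u_X\notin S$ of $K$ that splits completely in $L$ and is unramified in $r'$. Choose $z_X\in L^\times$ that is a uniformizer at one place $\tilde u_X\mid u_X$, and a unit at all other places above the chosen places.

Let $\kappa_X:G_L\to\mu_p\cong\mathbb F_p$ be the Kummer character of $z_X$. Let $x$ be a cocycle representing $\operatorname{cor}_{L/K}\sum_X\kappa_XX$. On inertia at $\tilde u_X$ it equals $\kappa_XX$, and this inertia group lies in $G_{F_\infty}$. Replace $r'$ by $(1+x)r'$. The image of $G_{F_\infty}$ now contains $1+W$.

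Perform the remaining steps to get $r$ over $B/J$. By Nakayama's lemma, the span of $\rho(G_{F_\infty})$ contains $M_n(I/J)$. Together with (2.2), this shows that $r$ spans.

Since $I/J$ is finite, inertia groups outside $S$ have finite image. For the same reason, $\rho$ agrees on an open subgroup of $G_v$ with the reduction of the lift in (2.1). Make a solvable base change that kills the ramification outside $S$, shrinks the decomposition groups at $S$ into these open subgroups, and preserves the image of $(r,\epsilon)$. ∎

### 4.2. Obstructions

Fix admissible lifts $\sigma_v$ of $\bar\rho|_{G_v}$ to $B$. A *solution* over a quotient $A$ of $B$ is a $Q$-representation $r$ over $A$, together with matrices $\alpha_v\in\mathrm{GL}_n(A)$, such that
$$\rho|_{G_v}=\alpha_v\sigma_v\alpha_v^{-1}\qquad(v\in S),$$
$$\rho(\tau_w)=1+s_w\,\rho(\varphi_w)\ \text{ for some }s_w\in\mathfrak m_A\qquad(w\in Q).\tag{TW}$$
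A solution remains one when $Q$ is enlarged, with $s_w=0$ at the new primes.

Suppose $A$ is finite and $N$ is large. The residue cardinality of $w_N$ is then $1$ modulo the exponent of $1+M_n(\mathfrak m_A)$. So lifts of $\bar\rho|_{G_{w_N}}$ are given by commuting pairs of matrices. Those satisfying (TW) are freely parametrized by $\rho(\varphi_w)$ and $s_w$. Hence (TW) is a formally smooth, conjugation invariant condition, whatever $\bar\rho(\varphi_w)$ is.

We use the usual obstruction theory, as in [CHT, §2.2]. Let $r$ be a solution over $A$, and let $Y$ be an $A$-module of finite length. Cochains below have coefficients in $M_n(Y)$.

Let $Z_w$ be the module of cocycles $x$ on $G_{w_N}$ such that $(1+x)\rho$ satisfies (TW) over $(A/\operatorname{Ann}Y)\oplus Y$, where $Y^2=0$. Let $\bar C_w^\bullet$ be the quotient of $C^\bullet(G_{w_N})$ by the subcomplex $C^0\to Z_w$. Define $\mathcal H(Y)$ to be the ultraproduct of the groups $H^2$ of the mapping fibres of
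$$C^\bullet(G_{K,S\cup Q_N})\longrightarrow\bigoplus_{v\in S}C^\bullet(G_v)\oplus\bigoplus_{w\in Q}\bar C^\bullet_w .$$
For finitely generated $Y$, take the inverse limit over finite quotients. The module $\mathcal H(Y)$ is an $A$-linear functor of $Y$. It depends only on $r$ modulo $\operatorname{Ann}Y$.

Let $A'\to A$ be a surjection of quotients of $B$ with square-zero kernel $Y$. There is an obstruction class in $\mathcal H(Y)$, functorial in $A'\to A$, that vanishes exactly when the solution lifts to $A'$.

To construct it for finite $A'$, choose a continuous set-theoretic lift of $r$ with multiplier $\mu$, lifts of the $\alpha_v$, and local lifts satisfying (TW). The failure of the first lift to be a homomorphism, together with its differences from the local lifts, is a 2-cocycle of the mapping fibre. Changing the choices changes this cocycle by an arbitrary coboundary. The general case follows by passing to the limit, since there are finitely many solutions over each finite ring.

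**Lemma 4.3.** *Let $r$ be a solution over $A$ that spans. Let $\beta\in\mathfrak m_B^a$, and let $Y$ be a finitely generated $A$-module. After enlarging $Q$, we have $\beta^8\mathcal H(Y)=0$.*

*Proof.* Adjoin the set $Q'$ of Proposition 3.2. For a finite quotient $Y'$ of $Y$, the trace pairing identifies the Tate dual of $M_n(Y')$ with $M_n(Y'^\vee)(1)$. Let
$$H_\perp(Y')\subset H^1\big(Q\cup Q',M_n(Y'^\vee)(1)\big)$$
consist of the classes orthogonal to $Z_w$ at every $w\in Q\cup Q'$. Let $H_0(Y')\subset H_\perp(Y')$ consist of those that are locally trivial at $S\cup Q\cup Q'$. The long exact sequence of the mapping fibre and Poitou–Tate duality give a natural exact sequence
$$0\to\big(H_\perp(Y')/H_0(Y')\big)^\vee\to\mathcal H(Y')\to H_0(Y')^\vee\to0 .$$

At $w\in Q'$ we have $s_w=0$. So $Z_w$ consists of all cocycles with $x(\tau_w)\in Y'\cdot\rho(\varphi_w)$. It contains the unramified cocycles, so its annihilator consists of unramified classes. Up to a unit, the local pairing of $x$ with an unramified $\phi$ is $\operatorname{tr}(x(\tau_w)\phi(\varphi_w))$. The annihilator is therefore the set of unramified classes with $t_\phi(\varphi_w)=0$.

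Thus $\varinjlim H_\perp(Y')$ embeds in the group of Proposition 3.2, and $\beta^4$ kills it. Now take the inverse limit of the exact sequences. ∎

### 4.3. Newton iteration

**Lemma 4.4.** *Let $A$ be a quotient of $B$. Let $b=\beta^8$ with $\beta\in\mathfrak m_B^a$, and let $J\subset A$ be an ideal on which multiplication by $b$ is injective. Suppose we are given a solution over $A/b^3J$ that spans. After enlarging $Q$, there is a solution over $A$ that agrees with it modulo $b^2J$.*

*Proof.* Put $Y=J/b^2J$. By Lemma 4.3, we may enlarge $Q$ once so that $b\mathcal H(Y)=0$. All the solutions constructed below agree modulo $b^2$, so they have the same $\mathcal H(Y)$.

Suppose we have a solution over $A/b^jJ$ with $j\ge3$. Consider the square-zero extensions
$$A/b^{j+2}J\to A/b^jJ\qquad\text{and}\qquad A/b^{j+1}J\to A/b^{j-1}J .$$
Multiplication by $b^j$ and by $b^{j-1}$ identifies their respective kernels with $Y$. The natural map from the first extension to the second induces multiplication by $b$ on $Y$.

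By functoriality, the obstruction for the second extension is $b$ times the obstruction for the first. So it is zero. We obtain a solution over $A/b^{j+1}J$ that agrees with the previous one modulo $b^{j-1}J$. These solutions converge as $j\to\infty$. ∎

*Proof of Theorem 4.1.* Write $\mathfrak m_B=(y_1,\dots,y_m)$, and put $b_i=y_i^{8a}$. We define ideals $0=J_0\subset J_1\subset\dots\subset J_m\subset I$. Given $J_{i-1}$, choose $e_i$ so that $b_i$ is injective on $b_i^{e_i}(I/J_{i-1})$. This is possible because $B$ is Noetherian. Put
$$J_i=J_{i-1}+b_i^{e_i+3}I .$$
Then $I/J_m$ is finite and $J_m\subset\mathfrak m_B^{a+1}I$. These ideals depend only on $B$, $I$ and $a$, and not on the number field.

Apply Proposition 4.2 with $J=J_m$. It provides a base change, lifts $\sigma_v$, and a solution over $B/J_m$ that spans, with $Q=\emptyset$.

For $i=m,\dots,1$, apply Lemma 4.4 with $A=B/J_{i-1}$, $b=b_i$ and $J=b_i^{e_i}(I/J_{i-1})$. This passes from a solution over $B/J_i$ to one over $B/J_{i-1}$. The solution is unchanged modulo $\mathfrak m_B^{a+1}I$, so it still spans and still lifts $r_I$. The last step gives a solution over $B$. ∎

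## 5. The tangent space at $\rho_0$

We now fix $F$ as in Theorem 4.1, and enlarge $E$ to contain all embeddings of $F$. Apply Proposition 3.2 once more, to $r_0$, with $Y=\mathcal O$ and $\beta$ a power of $\varpi$. Add the resulting primes to $Q$. This fixes $Q$. Put
$$d=1+n|Q|.$$

### 5.1. A Selmer bound

Let $V=\operatorname{ad}r_0$ and $V_j=V/\varpi^j$. For $v\mid p$, let $L_v\subset H^1(G_v,V)$ be the preimage of $H^1_g(G_v,V[1/p])$. For the other $v\in S$, let $L_v=H^1(G_v,V)$.

Since $\rho_0$ is automorphic, its Weil–Deligne representations are generic. This follows from local-global compatibility [BLGGT, Theorem 2.1.1] and [Al, Lemma 1.1.3]. Hence $L_v[1/p]=H^1_f(G_v,V[1/p])$; see [Al, Remark 1.2.9] and [NT, §1]. Therefore
$$\operatorname{rank}L_v-\operatorname{rank}H^0(G_v,V)=\begin{cases}[K_v:\mathbb Q_p]\,n(n-1)/2,&v\mid p,\\0,&v\nmid p.\end{cases}$$

Let $\mathrm{Sel}_j\subset H^1(Q,V_j)$ consist of the classes whose restriction at each $v\in S$ lies in the image of $L_v$. There is no condition at $Q$.

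**Lemma 5.1.** *As $j\to\infty$, we have $\operatorname{length}\mathrm{Sel}_j\le(d-1)j+O(1)$.*

*Proof.* Classes in the dual Selmer group are locally trivial at $Q$. Put $W=V\otimes(E/\mathcal O)(1)$. By our last choice of primes, the images of these classes with coefficients in $W$ lie in a fixed Artinian $\mathcal O$-module killed by a power of $\varpi$. This module is finite. The kernel of the change of coefficients has order at most that of $W^\Gamma$, which is finite by Schur's lemma. So the dual Selmer groups have bounded length.

Apply the Greenberg–Wiles formula for most $N$. Up to $O(1)$, the terms are as follows.

* The global $H^0$ terms contribute $0$.
* The places in $S$ contribute $j[K:\mathbb Q]n(n-1)/2$.
* Each real place contributes $-jn(n-1)/2$, since $\mu$ is totally odd.
* Each $w\in Q$ contributes the length of $H^0(G_{w_N},V_j(1))=V_j^{\varphi_w}$. This is $nj+O(1)$, since $w$ is regular.

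The sum is $n|Q|j+O(1)$. ∎

### 5.2. A ring of traces

Let $\Pi_N$ be the Galois group over $F$ of the maximal pro-$p$ extension of $F(\bar\rho,\zeta_p)$ unramified outside $S\cup Q_N$. The number of topological generators of $\Pi_N$ is bounded independently of $N$.

Choose a free profinite group $\mathcal F$ of finite rank and surjections $\psi_N:\mathcal F\to\Pi_N$. Among the generators of $\mathcal F$ we include symbols $\varphi_w,\tau_w$ for $w\in Q$, mapping to $\varphi_{w_N},\tau_{w_N}$. The representation $\bar\rho\psi_N$ is the same for most $N$, and we discard the other $N$.

Let $(P,\mathfrak m)$ be the universal deformation ring of the determinant, in Chenevier's sense, of this representation of $\mathcal F$. It is a complete Noetherian local $\mathcal O$-algebra [Ch, Propositions 3.3 and 3.7]. Let $T:\mathcal O[[\mathcal F]]\to P$ be the universal trace.

For $v\mid p$, let $\mathcal K_v\subset\mathcal O[[G_v]]$ be the intersection of the kernels of all semistable $E$-representations with weights in $[-h,h]$. A finite free $\mathcal O$-representation killed by $\mathcal K_v$ is semistable. Indeed, by compactness each of its finite quotients is killed by a finite intersection of these kernels. Each is therefore a quotient of a lattice in a semistable representation with weights in $[-h,h]$. Liu's theorem [Li] says that this implies semistability.

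Let $\mathcal K_N\subset\mathcal O[[\mathcal F]]$ be the preimage of the closed two-sided ideal of $\mathcal O[[\Pi_N]]$ generated by the $\mathcal K_v$. Let $\mathfrak J_N\subset P$ be generated by:

1. the elements $T(y)$ with $y\in\mathcal K_N$;
2. the elements $T(g')-\mu(\psi_Ng)\,T(g^{-1})$, where $g,g'\in\mathcal F$ and $\psi_N(g')=c\,\psi_N(g)\,c$.

For each $j$, the ideal $\mathfrak J_N+\mathfrak m^j$ has the same value $\mathfrak J^{(j)}$ for most $N$. Put $\mathfrak J=\bigcap_j\mathfrak J^{(j)}$. By completeness, $\mathfrak J+\mathfrak m^j=\mathfrak J^{(j)}$.

Compose the finite reductions of $\rho_B$ with $\psi_N$ and take limits. This gives a map $P\to B$. It kills $\mathfrak J$, because $r_B$ takes values in $\mathcal G_n$ and is admissible. Here we use that the $\overline{\mathbb Q}_p$-points of $B$ separate its elements.

Let $x_i:P\to\mathcal O$ be the composite with $\xi_i$. It is attached to $\lim_{\mathcal U}\rho_i\psi_N$. Put $\mathfrak p_i=\ker x_i$. Since $B$ is a domain, we obtain the only consequence of §4 that we need:

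**(5.1)** There is a prime ideal $\mathfrak r$ of $P$ with $\mathfrak J\subset\mathfrak r\subset\mathfrak p_0\cap\mathfrak p_1$.

**Proposition 5.2.** *The local ring $(P/\mathfrak J)_{\mathfrak p_0}$ has embedding dimension at most $d-1$.*

*Proof.* A tangent vector is a map $P/\mathfrak J\to E[\varepsilon]$ lifting $x_0$, where $\varepsilon^2=0$. As $\rho_0$ is absolutely irreducible, it comes from a representation $\rho_\varepsilon$ of $\mathcal F$ over $E[\varepsilon]$ lifting $\lim_{\mathcal U}\rho_0\psi_N$ [Ch, Theorem 2.22]. Its entries are linear combinations of translates of its trace, so it is continuous.

After scaling the tangent vector, $\rho_\varepsilon$ takes values in $\mathrm{GL}_n(\mathcal O[\varepsilon])$. The span of its image contains $\varpi^eM_n(\mathcal O[\varepsilon])$ for some $e$.

Fix $j$. For most $N$, the map $P\to\mathcal O[\varepsilon]/\varpi^{j+e}$ kills $\mathfrak J_N$. Thus $\operatorname{tr}\rho_\varepsilon(yg)\equiv0\pmod{\varpi^{j+e}}$ for all $y\in\mathcal K_N$ and $g\in\mathcal F$. It follows that $\rho_\varepsilon(\mathcal K_N)\equiv0\pmod{\varpi^j}$. So $\rho_\varepsilon\bmod\varpi^j$ factors through $\Pi_N$ and is killed by each $\mathcal K_v$.

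Letting $j$ vary, we obtain a representation $(1+\varepsilon\phi)\rho_0$ of $\Gamma_F$, for a cocycle $\phi:\Gamma_F\to V$. Its restriction to $G_v$ is semistable for $v\mid p$. So $[\phi|_{G_v}]\in L_v$ for all $v\in S$.

The conjugate cocycle $\phi^c(\gamma)=-{}^t\phi(c\gamma c)$ corresponds to the conjugate dual representation twisted by $\mu$. The relations of type 2 give $t_{\phi^c}=t_\phi$. By Lemma 3.1, after scaling again, $\phi-\phi^c$ is a coboundary. As $p$ is odd, the class of $\phi\bmod\varpi^j$ then descends to an element of $\mathrm{Sel}_j$.

Now take $s$ linearly independent tangent vectors. A determinant in characteristic zero is determined by its trace, so the functions $t_{\phi_1},\dots,t_{\phi_s}$ are linearly independent. Choose $\gamma_1,\dots,\gamma_s\in\Gamma_F$ with $\det(t_{\phi_i}(\gamma_l))\ne0$. The map
$$\mathrm{Sel}_j\to(\mathcal O/\varpi^j)^s,\qquad[\phi]\mapsto(t_\phi(\gamma_l))_l,$$
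has cokernel of bounded length. Lemma 5.1 gives $s\le d-1$. ∎

## 6. A lemma in commutative algebra

Our patched module need not be finitely generated, and $\mathfrak J$ need not kill it. The following lemma replaces the usual argument on supports.

**Lemma 6.1.** *Let $M$ be any $P$-module. Suppose that $H^i_{\mathfrak m}(M)=0$ for $i<d$, and that $\mathfrak J$ kills $H^i_{\mathfrak m}(M)$ for all $i$. If $\operatorname{Hom}_P(M,P/\mathfrak p_0)\ne0$, then $\operatorname{Hom}_P(M,P/\mathfrak p_1)\ne0$.*

*Proof.* Let $\mathfrak q=(g_1,\dots,g_s)$ be the kernel of $P\to(P/\mathfrak J)_{\mathfrak p_0}$. Choose $u\notin\mathfrak p_0$ with $u\mathfrak q\subset\mathfrak J$. By (5.1), $\mathfrak q\subset\mathfrak r\subset\mathfrak p_1$.

All minimal primes over $\mathfrak q$ lie in $\mathfrak p_0$, and $P$ is catenary. So Proposition 5.2 gives
$$\dim P/\mathfrak q=1+\dim(P/\mathfrak J)_{\mathfrak p_0}\le d .$$
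We claim that $H^d_{\mathfrak m}(M/\mathfrak qM)\neq0$. Suppose it is zero.

Put $C_0=M$, and let $C_l$ be the cone of multiplication by $g_l^{2^{l-1}}$ on $C_{l-1}$. By the long exact sequences and induction, $(u\mathfrak q)^{2^l}$ kills $H^*_{\mathfrak m}(C_l)$. The kernel of $H^*_{\mathfrak m}(C_{l-1})\to H^*_{\mathfrak m}(C_l)$ is the image of $g_l^{2^{l-1}}$, so $u^{2^{l-1}}$ kills it. Hence $u^{2^s}$ kills the kernel of $H^*_{\mathfrak m}(M)\to H^*_{\mathfrak m}(C_s)$.

The Koszul complex $C_s$ lies in degrees $\le0$, and its cohomology is killed by a power of $\mathfrak q$. On modules killed by a power of $\mathfrak q$, the functor $H^i_{\mathfrak m}$ vanishes for $i>d$ and is right exact for $i=d$. The module $H^0(C_s)$ has a finite filtration whose graded pieces are quotients of sums of copies of $M/\mathfrak qM$. So $H^i_{\mathfrak m}(C_s)=0$ for all $i\ge d$. Combining this with the hypothesis for $i<d$, we see that $u^{2^s}$ kills every $H^i_{\mathfrak m}(M)$.

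The complex $R\Gamma_{\mathfrak m}(M)$ is bounded, and
$$R\Gamma_{\mathfrak m}(M)\otimes^{\mathbf L}_PP/\mathfrak m^j\simeq M\otimes^{\mathbf L}_PP/\mathfrak m^j .$$
So a fixed power of $u$ kills $M/\mathfrak m^jM$ for all $j$. But $M$ has a quotient isomorphic to $P/\mathfrak p_0=\mathcal O$, and $x_0(u)\neq0$. This contradiction proves the claim.

The claim forces $\dim P/\mathfrak q=d$. By Proposition 5.2, $(P/\mathfrak J)_{\mathfrak p_0}$ is regular, so its subring $R=P/\mathfrak q$ is a domain. Let $\omega=H^d_{\mathfrak m}(R)^\vee$ be the canonical module of $R$. It is finitely generated and torsion-free.

Since $H^d_{\mathfrak m}(M/\mathfrak qM)=M\otimes_PH^d_{\mathfrak m}(R)$, Matlis duality gives $\operatorname{Hom}_P(M,\omega)\neq0$. So $M$ has a finitely generated quotient $M'$ that is faithful over $R$. By Nakayama's lemma, $M'/\mathfrak p_1M'$ has positive rank over $P/\mathfrak p_1=\mathcal O$. It therefore has a nonzero map to $P/\mathfrak p_1$. ∎

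## 7. Proof of Theorem A

Let $G/K$ be the unitary group in $n$ variables for $F/K$ that is compact at infinity and quasi-split at all finite places. Let $U=\prod U_v$ be hyperspecial outside $S$ and Iwahori above $p$. At the remaining places of $S$, take $U_v$ sufficiently small and torsion-free.

Let $U_{0,N}\subset U$ be the subgroup with Iwahori level at $Q_N$. Let $U_{1,N}$ be the kernel of the map given by diagonal entries,
$$U_{0,N}\to\Delta_N=\prod_{w\in Q}\big(k(w_N)^\times\otimes\mathbb Z/p^N\big)^n .$$
Let $M^\circ$, $M_{0,N}$ and $M_{1,N}$ be the $\mathcal O$-modules of algebraic modular forms of levels $U$, $U_{0,N}$ and $U_{1,N}$. We take the weight corresponding to $\rho_0$, and localize at the maximal ideal of the Hecke algebra attached to $\bar\rho$.

We use the following standard facts, none of which needs a residual hypothesis. See [La, Corollaire 5.3 and Théorème 5.4], [BLGGT, Theorem 2.1.1] and [CHT, §3.3]. The same setting is used in [NT, §4].

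* **Galois representations.** Each eigensystem in $M_{1,N}$ has an attached semisimple representation of $\Pi_N$. It is conjugate self-dual with multiplier $\mu$, and semistable above $p$ with the weights of $\rho_0$. At split places away from $p$ it is compatible, up to semisimplification, with the local Langlands correspondence. If it is irreducible, it is automorphic.
* **Descent.** The representation $\rho_0$ occurs in $M^\circ$.
* **Freeness.** $M_{1,N}$ is free over $\mathcal O[\Delta_N]$, and its module of coinvariants is $M_{0,N}$.

The Hecke algebras are reduced and $\mathcal O$-flat. By Chebotarev's theorem they carry determinants of $\Pi_N$ interpolating these representations. So $P$ acts on all three modules through $\psi_N$, and $\mathfrak J_N$ acts as zero.

### 7.1. The patched module

Let $\Lambda=\mathcal O[[z_{w,i}:w\in Q,\ 1\le i\le n]]$, with maximal ideal $\mathfrak n$ and augmentation ideal $\mathfrak a=(z_{w,i})$. It has dimension $d$. Map it onto $\mathcal O[\Delta_N]$ by sending $1+z_{w,i}$ to the generator of the $(w,i)$ factor that corresponds to $\tau_{w_N}$ under class field theory. Put
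$$M=\varprojlim_j\prod\nolimits_{\mathcal U}M_{1,N}/\mathfrak n^j,\qquad M_0=\varprojlim_j\prod\nolimits_{\mathcal U}M_{0,N}/\varpi^j .$$
The $j$-th term defining $M$ is flat, hence free, over the finite local ring $\Lambda/\mathfrak n^j$. It is the reduction of the next term. So $M$ is the completion of a free $\Lambda$-module. In particular, $M$ is $\Lambda$-flat and $M/\mathfrak aM=M_0$.

Every sequence $(u_N)$ in $P$ acts on $M$. We let $P$ act through constant sequences. On $M^\circ$ we let $P$ act through the limit along $\mathcal U$ of its actions via $\psi_N$. We now check the three hypotheses of Lemma 6.1.

*Vanishing below degree $d$.* Let $e_{w,1},\dots,e_{w,n}\in\mathfrak m$ be the nonleading coefficients of the universal characteristic polynomial of $\tau_w-1$. An irreducible smooth representation with a $U_{1,N}$-fixed vector at $w_N$ is a subquotient of a tame principal series. Local-global compatibility therefore shows that the $e_{w,i}$ act on $M_{1,N}$ as the coefficients of $\prod_i(X-z_{w,i})$.

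These coefficients, together with $\varpi$, form a system of parameters of $\Lambda$. So $\varpi$ and the $e_{w,i}$ form an $M$-regular sequence of length $d$ in $\mathfrak m$. Thus $H^i_{\mathfrak m}(M)=0$ for $i<d$.

*The action of $\mathfrak J$.* Let $f\in\mathfrak J$, and let $y_1,\dots,y_m$ generate $\mathfrak m^j$. For most $N$ we can write $f=f_N+\sum_lu_{l,N}y_l$ with $f_N\in\mathfrak J_N$. So $f$ acts on $M$ as $\sum_lu_ly_l$, where the $u_l$ are $P$-linear endomorphisms. Hence $f$ kills the $\mathfrak m^j$-torsion of $H^i_{\mathfrak m}(M)$. As $j$ is arbitrary, $f$ kills $H^i_{\mathfrak m}(M)$.

*A functional at $x_0$.* Inclusion and trace give $P$-linear maps $\iota:M^\circ\to M_0$ and $\mathrm{Tr}:M_0\to M^\circ$. The composite $\mathrm{Tr}\circ\iota$ is multiplication by $\lim[U:U_{0,N}]=(n!)^{|Q|}\neq0$. Since $\rho_0$ occurs in $M^\circ$, there is a nonzero $P$-linear map $M^\circ\to P/\mathfrak p_0$. Its composite with $M\to M_0\to M^\circ$ is nonzero.

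Lemma 6.1 now gives a nonzero $P$-linear map $f:M\to P/\mathfrak p_1$.

### 7.2. Removing the auxiliary level

Since $\rho_1$ is unramified at $Q_N$, we have $x_1(e_{w,i})=0$. Each $z_{w,i}^n$ lies in the ideal generated by the nonleading coefficients of $\prod_i(X-z_{w,i})$. So $f(\mathfrak a^lM)=0$ for some $l$. Take $l$ minimal. For a suitable $z\in\mathfrak a^{l-1}$, the map $m\mapsto f(zm)$ induces a nonzero $P$-linear map
$$f_0:M_0\to P/\mathfrak p_1 .$$

Let $q$ be the residue cardinality of $w_N$, and choose $q^{1/2}\equiv1\pmod{p^N}$. By the Bernstein presentation, the Iwahori–Hecke algebra at $w_N$ modulo $p^N$ is
$$(\mathcal O/p^N)[X_1^{\pm1},\dots,X_n^{\pm1}]\rtimes S_n .$$
The element $\mathbf e=\sum_{\sigma\in S_n}\sigma$ acts as the trace to hyperspecial level. Write
$$\prod_{i\ne l}(X_i-Z_l)=\sum_\nu A_\nu(X)B_\nu(Z).$$
The left side vanishes when $Z$ is a nontrivial permutation of $X$. Therefore
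$$\sum_\nu A_\nu(X)\,\mathbf e\,B_\nu(X)=\prod_{i\ne l}(X_i-X_l).$$
By local-global compatibility, the right side acts on $M_{0,N}/p^N$ as $\pm D_w$, where $D_w\in P$ is the discriminant of the universal characteristic polynomial of $\varphi_w$.

Multiply these identities over $w\in Q$ and pass to the limit. We find that multiplication by $D=\prod_wD_w$ on $M_0$ is a finite sum of $P$-linear maps that factor through $M^\circ$. Since all primes in $Q$ are regular, $x_1(D)\neq0$. So $f_0\circ D\ne0$, and there is a nonzero $P$-linear map $M^\circ\to P/\mathfrak p_1$.

The module $M^\circ$ is finite over $\mathcal O$. Hence some eigensystem in $M^\circ$ has a Galois representation $\rho'$ with
$$\lim\nolimits_{\mathcal U}\operatorname{tr}\rho'\psi_N=\lim\nolimits_{\mathcal U}\operatorname{tr}\rho_1\psi_N .$$
Choose a lattice for $\rho'$. Modulo any $\varpi^j$, both $\rho'\psi_N$ and $\rho_1\psi_N$ are independent of $N$ for most $N$. Since $\psi_N$ is surjective, $\operatorname{tr}\rho'\equiv\operatorname{tr}\rho_1\pmod{\varpi^j}$. This holds for all $j$, so $\rho'\cong\rho_1$. As $\rho_1$ is irreducible, it is automorphic. This proves Theorem A. ∎

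## 8. Proof of Theorem B

Let $\rho$ be a totally odd two-dimensional representation of $G_K$. Then $(\rho|_{G_F},\det\rho)$ is polarized, by the form $\det(x,\rho(c)y)$. If $\rho|_{G_F}$ is irreducible, then $\rho$ is automorphic if and only if $\rho|_{G_F}$ is [BLGGT, Lemma 2.2.2].

Let $\mathcal E$ be an elliptic curve over a totally real field $K$. We may assume that $\mathcal E$ has no complex multiplication and that $K\ne\mathbb Q$. By Serre's open image theorem, its $3$-adic representation is nondegenerate over every CM extension. Take $p=3$. By Theorem A, it suffices to find, over a solvable totally real extension, a modular non-CM curve $\mathcal E'$ such that:

* **(a)** $\mathcal E'[3]^{\mathrm{ss}}\cong\mathcal E[3]^{\mathrm{ss}}$;
* **(b)** the two $3$-adic representations are potentially connected at every finite place.

We use two results of [FLS, Theorems 3 and 5]. First, $\mathcal E$ is modular if $\mathcal E[3]$ is absolutely irreducible over $K(\zeta_3)$. Second, all but finitely many $j$-invariants in $K$ belong to modular curves.

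**Lemma 8.1.** *Condition (b) holds if $j'=j(\mathcal E')$ is close enough to $j=j(\mathcal E)$ at all $v\mid3$, and $j$ and $j'$ are nonintegral at the same places $v\nmid3$.*

*Proof.* For $v\nmid3$, use Remark 1.1. Let $v\mid3$. The assertion is insensitive to twists, so we may use Weierstrass equations that vary continuously with $j'$ near $j$. Choose a finite extension $L/K_v$ over which $\mathcal E[12]$ is trivial.

Given $m\ge1$, Krasner's lemma shows that $\mathcal E'[4\cdot3^m]\cong\mathcal E[4\cdot3^m]$ over $L$ when $j'$ is close enough to $j$. Both curves are then semistable over $L$, since their $4$-torsion is rational. They define points $x,x'$ of a fixed semistable lifting ring, with $x\equiv x'\pmod{3^m}$.

Choose a function on this ring that vanishes on every component not containing $x$, but not at $x$. For large $m$ it is nonzero at $x'$. So every component through $x'$ contains $x$. ∎

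We may assume that $\mathcal E[3]$ is absolutely reducible over $K(\zeta_3)$. Let $H\subset\mathrm{GL}_2(\mathbb F_3)$ be the image of $G_K$.

**Case 1: $H$ is reducible.** Then $\mathcal E$ gives a $K$-point of $X_0(3)$, so
$$j=\frac{(t+27)(t+3)^3}{t}\qquad\text{for some }t\in K^\times.$$
At $v\nmid3$, this is nonintegral exactly when $v(t)\ne0$. Let $u\in\mathcal O_K^\times$ have infinite order. Let $\mathcal E'$ be a curve with parameter $t'=tu^{m!}$.

As $m\to\infty$, the invariants $j'$ tend to $j$ at the places above $3$, and each value occurs only finitely often. So for large $m$, the curve $\mathcal E'$ is modular, has no complex multiplication, and satisfies (b).

We have $\mathcal E[3]^{\mathrm{ss}}=\chi\oplus\chi\bar\epsilon$ and $\mathcal E'[3]^{\mathrm{ss}}=\chi'\oplus\chi'\bar\epsilon$, where $\chi$ and $\chi'$ take values in $\{\pm1\}$. Twisting $\mathcal E'$ by $\chi\chi'$ gives (a). So $\mathcal E$ is modular.

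**Case 2: $H$ is irreducible.** As $H$ does not contain $\mathrm{SL}_2(\mathbb F_3)$, its order is prime to $3$. The group $H\cap\mathrm{SL}_2(\mathbb F_3)$ is then a proper, noncentral subgroup of the quaternion group. So $|H|=8$, and $H$ normalizes the split Cartan subgroup generated by $-1$ and complex conjugation.

Thus $\mathcal E$ gives a $K$-point of the modular curve attached to this normalizer. Its $j$-map [Zy, §1] gives
$$j=(3g)^3,\qquad g=\frac{(t+1)(t-3)}{t},\qquad t\in K^\times.$$
Again, at $v\nmid3$ this is nonintegral exactly when $v(t)\ne0$.

Since $j\neq0,1728$, the four subgroups of order $3$ in $\mathcal E$ correspond equivariantly to the four distinct roots of $(x+27)(x+3)^3=jx$. The substitutions $z=3g/(x+3)$ and $x=27/(z^3-1)$ identify these with the roots of
$$z^4-gz^3+8z+g=\big(z^2+(1-t)z+1+t\big)\big(z^2+(1+3/t)z+1-3/t\big).$$
The two factors have discriminants $D(t)=t^2-6t-3$ and $-3D(t)/t^2$. Now $\mathrm{PGL}_2(\mathbb F_3)$ is the full permutation group of the four subgroups. So the square class of $D(t)$ determines the projective representation on $\mathcal E[3]$.

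If $D(t)$ is totally positive or totally negative, then $K(\sqrt{D(t)})$ or $K(\sqrt{-3D(t)})$ is totally real. Over that field $\mathcal E$ falls under Case 1, and modularity descends.

Otherwise, Dirichlet's unit theorem gives a unit $u$ with $|u|>1$ at the real places where $D(t)>0$, and $|u|<1$ at those where $D(t)<0$. Let $\mathcal E'$ have parameter $t'=tu^{m!}$ with $m$ large. As before, $\mathcal E'$ is modular, has no complex multiplication, and satisfies (b).

The polynomial $D$ is positive near $\infty$ and negative near $0$. So $D(t)D(t')$ is totally positive. Over the totally real field $K(\sqrt{D(t)D(t')})$, the two projective mod $3$ representations are conjugate. A quadratic twist of $\mathcal E'$ over this field satisfies (a). So $\mathcal E$ is modular. ∎

## 9. Proof of Theorem C

We use the known existence of automorphic lifts with prescribed local behaviour in the adequate case.

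> **(P)** Let $\zeta_p\notin F$, and let $S$ be a finite set of places of $K$, split in $F$ and containing those above $p$. Let $(\bar\sigma,\bar\mu)$ be the reduction of an ordinary, potentially crystalline, automorphic polarized pair unramified outside $S$. Suppose $\bar\sigma(G_{F(\zeta_p)})$ is adequate. Let $\mu$ be a de Rham lift of $\bar\mu$ unramified outside $S$. For $v\in S$, let $\rho_v$ lift $\bar\sigma|_{G_v}$. Suppose the $\rho_v$ above $p$ have distinct Hodge–Tate weights, and are either all potentially diagonalizable or all semistable and ordinary. Then $\bar\sigma$ has an automorphic lift $(\rho_0,\mu)$, unramified outside $S$, such that $\rho_0|_{G_v}$ and $\rho_v$ lie on a common component for every $v\in S$.

The potentially diagonalizable case is [BLGG, Theorem A.4.1]. In the ordinary case, the deformation ring with the prescribed components is finite over $\mathcal O$ by [T12, Theorem 10.2], and has dimension at least $1$ by [BLGGT, Proposition 1.5.1]. It therefore has a characteristic zero point, which is automorphic by [T12, Theorem 9.1].

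Now let $\rho$ be as in Theorem C. If $\rho$ is induced from a character, it is automorphic by class field theory and automorphic induction. Otherwise its projective image is Zariski dense in $\mathrm{PGL}_2$, and we may make arbitrary solvable totally real base changes.

Choose an odd representation $\bar\sigma:G_{\mathbb Q}\to\mathrm{GL}_2(\mathbb F_p)$ with dihedral image of order $8$. We require it to be trivial at $p$, with splitting field linearly disjoint from $K(\zeta_p)$. One can take a suitable quartic $x^4+Ax^2+B$, by weak approximation and Hilbert irreducibility.

The image of $\bar\sigma$ is irreducible of order prime to $p$, hence adequate. Also, $\bar\sigma$ is induced from an imaginary quadratic field in which $p$ splits. So it is the reduction of an ordinary, potentially crystalline CM form of weight two.

Let $S$ contain the places above $p$ and those where this form or $\rho$ ramifies. Make a base change, preserving the image of $(\bar\sigma,\bar\epsilon)$, after which $\bar\sigma$ and $\bar\rho$ are trivial at $S$ and $\rho$ is semistable above $p$. Put $\rho_v=\rho|_{G_{K_v}}$ for $v\in S$.

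There are three quadratic characters $\kappa$ with $\bar\sigma\otimes\kappa\cong\bar\sigma$. For each, add to $S$ a place $u$ that splits in $K(\zeta_p)$ and has $\kappa(\mathrm{Frob}_u)=-1$. Let $\rho_u$ be a lift of $\bar\sigma|_{G_{K_u}}$ that is the sum of an unramified character and a ramified one.

Complex conjugation lies in an abelian subgroup of index two in the image of $\bar\sigma$. So $\bar\sigma$ becomes reducible over a real quadratic field. The ratio of its two characters is totally odd, and so is the corresponding ratio for $\bar\rho$. Their quotient is totally even. Hence there is a tower of abelian totally real extensions $K'/K$ with
$$\bar\sigma|_{G_{K'}}\cong\bar\rho^{\,\mathrm{ss}}|_{G_{K'}}\otimes\eta$$
for some character $\eta$.

Choose a CM quadratic extension $F/K$ in which $S$ splits, linearly disjoint from $K'(\bar\sigma,\zeta_p)$. Then $\zeta_p\notin FK'$. Apply (P) with $\mu=\det\rho\cdot[\det\bar\sigma/\det\bar\rho]$, where brackets denote Teichmüller lifts. We obtain an automorphic $\rho_0$.

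This $\rho_0$ is not induced. Otherwise $\rho_0\cong\rho_0\otimes\kappa$ for one of the three characters $\kappa$. Inertial types are constant on components, so at the corresponding place $u$, the representation $\rho_0$ is a sum of two characters that differ on inertia. Such a sum is not isomorphic to its unramified quadratic twist. Thus $\rho_0$ has Zariski dense projective image, and it is nondegenerate over $FK'$.

Over $FK'$, the representations $\rho_0$ and $\rho\otimes[\eta]$ have the same multiplier and the same semisimplified reduction. They are potentially connected at the original places of $S$, by construction. Both are potentially unramified at all other finite places, so Remark 1.1 applies there. Theorem A shows that $\rho\otimes[\eta]$ is automorphic over $FK'$. Untwisting and descending proves Theorem C. ∎
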